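\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{qn}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Hyp}{\mathbb H}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\CC}{\mathcal C}
\newcommand{\til}{\widetilde}
\newcommand{\Mb}{\overline M}

\begin{document}

\title{Cannon-Thurston Maps without a Lower Curvature Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a tame, complete Riemannian $3$-manifold with sectional curvature at most $-1$. We prove that $\pi_1(M)$ has a Cannon-Thurston map whenever its critical exponent is finite. Parabolics and compressible ends are allowed, and the curvature need not be bounded below. In constant curvature this gives Mj's existence theorem for all finitely generated Kleinian groups, with no appeal to a Minsky model. The proof rests on polynomial growth of the thick part of the convex core.
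\end{abstract}

\subjclass[2020]{57K32, 20F67 (Primary); 53C20, 30F40 (Secondary)}
\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a complete, simply connected Riemannian $3$-manifold with sectional curvature at most $-1$. Let $G$ be a finitely generated group acting freely and properly discontinuously on $X$ by orientation-preserving isometries, with infinite limit set $\Lambda_G\subset\partial X$. The first half of Thurston's Problem 14 \cite{Th} was posed for $X=\Hyp^3$, but it makes sense in this generality.

\begin{qn}\label{qn}
Let $\Gamma$ be a geometrically finite Kleinian group and $\Gamma\to G$ an isomorphism under which parabolics remain parabolic. Does the induced map between orbits extend continuously to a map $\Lambda_\Gamma\to\Lambda_G$?
\end{qn}

Such an extension is a \textbf{Cannon-Thurston map}, after \cite{CT}. For $X=\Hyp^3$ it was constructed for geometrically finite groups in \cite{Fl}, under bounded geometry assumptions in \cite{Mi1,Mit,Kl,Miy,Sou}, and for punctured torus groups in \cite{Mc}. Mj settled the case of surface groups in \cite{Mj1}. In \cite{Mj2} he treated all finitely generated Kleinian groups whose degenerate ends admit a Minsky model. Such models are built in \cite{Mi2,BCM} for incompressible ends; for compressible ends see the appendix of \cite{Mj2} and the preprint \cite{Bo2}. The coarse methods of \cite{Mit,Bo3} allow variable curvature, but need bounded geometry. Outside dimension three Cannon-Thurston maps can fail to exist, both in hyperbolic groups \cite{BR} and in real hyperbolic spaces \cite{Du}.

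We need two definitions. The manifold $M=X/G$ is \textbf{tame} if it is the interior of a compact manifold $\Mb$. The \textbf{critical exponent} of $G$, for any base point $o\in X$, is
\[
\delta(G)=\limsup_{R\to\infty}\frac1R\log\#\{g\in G: d(o,go)\le R\}.
\]

\begin{theorem}\label{main}
Suppose that $M$ is tame and $\delta(G)<\infty$. Then Question \ref{qn} has an affirmative answer. Moreover, the orbit map $G\to X$ extends continuously to the Floyd compactification of $G$.
\end{theorem}

Both hypotheses are automatic when the curvature is also bounded below. Theorem \ref{main} therefore contains the existence theorem of \cite{Mj2} and removes its assumption about models. There are three main ingredients.

\begin{enumerate}
\item[a)] We sweep the ends of $M$ inwards by surfaces, in such a way that only boundedly many steps of the sweep occur near any given place (Proposition \ref{sweep}). The outermost surface is obtained by shrinkwrapping in a branched cover, following \cite{Ca,CG,Som}. The steps are pants moves, as in \cite{Br}. They are ordered by a crude form of the hierarchies of \cite{MM}, built only from curves of bounded length (compare \cite{Mi2}).
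\item[b)] The sweep forces the thick part of the convex core to have polynomial growth (Proposition \ref{growth}). The underlying principle, that a large binary tree cannot be swept by a few searchers, is due to Parsons \cite{Pa}.
\item[c)] Polynomial growth is too slow to offset the exponential divergence of geodesics. As a result, the tracks of the sweep stay away from a compact core even after they are straightened (Lemma \ref{tracks}). These tracks play the part that flow lines play in \cite{CT,Miy,Fr} and that rays play in \cite{Mj2}.
\end{enumerate}

\begin{remark}
The ideal statement would assume only finite generation and the upper curvature bound. We have not been able to remove the hypothesis $\delta(G)<\infty$, which enters only through Lemma \ref{packing}, and we know no counterexample without it. We also do not describe the point pre-images, which \cite{Mj2} does in constant curvature.
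\end{remark}

\subsection{Outline of Paper and Scheme of Proof}
Section \ref{prel} fixes a geometrically finite model $Y$ for $G$ and reduces Theorem \ref{main} to a comparison between geodesics of $X$ and of $Y$. It also derives a thick-thin decomposition from $\delta(G)<\infty$. Section \ref{sec-sweep} constructs the sweeps.

Section \ref{sec-ct} proves the theorem. We cut a geodesic of $X$ into its excursions outside the preimage of a compact core. A parity argument carries each excursion down the tracks of a sweep to a path in a boundary subgroup of $G$. Since that subgroup is a free product of surface groups and cyclic groups, planar separation shows that the path passes near the corresponding geodesic of $Y$. A variant of the Morse Lemma then assembles the excursions. Applications are in Section \ref{sec-app}.

\section{Preliminaries}\label{prel}

From now on $G$ satisfies the hypotheses of Theorem \ref{main}. If $M$ is closed, the orbit map is a quasi-isometry and the theorem is classical, so we assume $\partial\Mb\neq\emptyset$. A \textbf{standard core} is the complement in $\Mb$ of an open collar of $\partial\Mb$. Every compact subset of $M$ lies in one. We write $N_t(\cdot)$ for closed $t$-neighborhoods, and use the same letter for a point of $X$ and its image in $M$.

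We refer to \cite{BH} for CAT$(-1)$ geometry. Triangles, possibly ideal, are $1$-slim, and quadrilaterals are $2$-slim. For an isometry $g$ the function $d_g(x)=d(x,gx)$ is convex, and we put $\ell(g)=\inf d_g$. Let $\HH$ be the union of the geodesics with both ends in $\Lambda_G$. It is $2$-quasiconvex, and the axes of loxodromic elements are dense in it. There is a constant $c_0$ such that any two points of $Go$ lie within $c_0$ of a common axis.

We may assume that \emph{the primitive closed geodesics of $M$ are simple and pairwise disjoint}. For finitely many free homotopy classes this is an open and dense condition on the metric: one pushes a strand off a crossing and makes it geodesic again by a small conformal change (compare \cite[Lemma 5.5]{Ca}). Apply Baire's theorem and rescale. The new metric is bi-Lipschitz to the old one, so neither the hypotheses nor the conclusion are affected.

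\subsection{Cannon-Thurston Maps}

\begin{lemma}\label{model}
The manifold $M$ admits a geometrically finite hyperbolic structure without rank one cusps.
\end{lemma}

\begin{proof}
A subgroup $A\cong\Z^2$ of $G$ contains no loxodromic, so it fixes a point $p\in\partial X$ and the horospheres about $p$. Push an $A$-equivariant map of the plane towards $p$. The displacements of the generators tend to zero on it, so the resulting tori leave every compact subset of $M$. They end up in the collar of a component of $\partial\Mb$, which must be a torus. Thus $A$ is peripheral. Since $\Mb$ is irreducible, Thurston's hyperbolization theorem \cite{Th} applies.
\end{proof}

Let $Y\subset\Hyp^3$ be the convex hull of the limit set for this structure, with its $G$-action and a base point $y_0$. By the lemma, maximal abelian subgroups of $G$ are malnormal and isomorphic to $\Z$ or $\Z^2$, and $G$ is hyperbolic relative to those of rank two.

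Floyd \cite{Fl} proved that the orbit map of a geometrically finite Kleinian group extends continuously to its Floyd compactification. The boundary map is two-to-one over rank one parabolic points and one-to-one elsewhere. In particular the Floyd boundary of $G$ is $\partial Y$. We use the criterion of \cite{Mit} in the following form.

\begin{lemma}\label{crit}
Suppose that for each $r_1$ there is $R_1$ such that, for all $a,b\in G$, if $[ao,bo]$ meets $B(o,r_1)$ then $[ay_0,by_0]$ meets $B(y_0,R_1)$. Then Theorem \ref{main} holds.
\end{lemma}

\begin{proof}
If $a_ny_0$ and $b_ny_0$ tend to the same point of $\partial Y$, then $[a_no,b_no]$ leaves every compact set. Hence $a_no$ and $b_no$ have a common limit, and the orbit map extends continuously to $\partial Y$. For $\Gamma$ as in Question \ref{qn}, the quotient map $\partial Y\to\Lambda_\Gamma$ identifies only the fixed point pairs of elements that are parabolic in $\Gamma$. These elements are parabolic on $X$, so the extension factors through $\Lambda_\Gamma$.
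\end{proof}

\subsection{Packing}
Let $\mu(x)$ be the least $t$ such that the elements with $d_g(x)\le t$ generate a non-abelian group. The function $\mu$ is $G$-invariant and $2$-Lipschitz.

\begin{lemma}\label{packing}
For each $t>0$ there is an integer $n(t)$ such that, if $\mu(x)\le t$, then at most $n(t)$ elements satisfy $d_g(x)\le t$. In particular $d_g(x)>t/n(t)$ for all $g\neq1$.
\end{lemma}

\begin{proof}
Cui, Jiang and Yang \cite{CJY} prove that a non-elementary relatively hyperbolic group has a constant $\kappa>0$ with the following property. If a finite symmetric set $\Sigma\ni 1$ generates a non-elementary subgroup, then $\lim\frac1k\log\#\Sigma^k\ge\kappa\log\#\Sigma$. Take $\Sigma=\{g:d_g(x)\le t\}$. Elements of $\Sigma^k$ move $x$ at most $kt$, so $\kappa\log\#\Sigma\le t\,\delta(G)$. For the last assertion consider the powers of $g$.
\end{proof}

\begin{lemma}\label{displ}
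Given $L,\eta>0$ there is $C$ such that the following hold. In (1) and (2), $g$ may be any isometry of any complete CAT$(-1)$ space.
\begin{enumerate}
\item If $d_g\le L$ at both ends of a segment, then $d_g\le\ell(g)+\eta$ at each of its points at distance at least $C$ from both ends.
\item If $\ell(g)\ge\eta$, then $\{d_g\le L\}/\langle g\rangle$ has diameter at most $C$.
\item If $g,h\in G$ do not commute, then $\{d_g\le L\}\cap\{d_h\le L\}$ has diameter at most $C$ and lies in $N_C(\HH)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\sigma$ be the segment and let $\theta>0$. By exponential convergence there is $s$, with $|s|\le L$, such that
\begin{equation}\label{shift}
d(g\sigma(t),\sigma(t+s))\le\theta
\end{equation}
whenever $\sigma(t)$ is far from the ends, in terms of $L$ and $\theta$. If $z\in\sigma$ is far from the ends in terms of an integer $k$ as well, then
\[
d(z,g^{2k}z)-d(z,g^kz)\ge k|s|-3k\theta.
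\]
By hyperbolicity, the left side exceeds $\ell(g^k)=k\ell(g)$ by at most a universal constant. For small $\theta$ and large $k$ we get $d_g(z)\le|s|+\theta\le\ell(g)+\eta$.

(2) Projection to the axis contracts exponentially, so $\{d_g\le L\}$ lies within bounded distance of the axis.

(3) Suppose that the intersection contains a very long segment. Applying \eqref{shift} to $g$ and $h$, we see that $u=[g,h]$ and $v=[g,h^{-1}]=h^{-1}u^{-1}h$ move its midpoint at most $4\theta$. If $u$ and $v$ commuted, malnormality would make $h$ commute with $u$, hence with $ghg^{-1}$, hence with $g$. So they do not commute, and for small $\theta$ this contradicts Lemma \ref{packing}. Finally, if $g$ and $h$ move $x$ at most $L$, they move a nearest point of $\HH$ a bounded amount. That point is therefore within bounded distance of $x$.
\end{proof}

\subsection{Thin Parts}
Fix $0<\eta<\min\{1,300/n(300)\}$. For a maximal abelian subgroup $A$ put
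\[
T_A=\{x\in X: d_g(x)\le\eta\text{ for some }g\in A\setminus\{1\}\},\qquad T=\bigcup_A T_A .
\]
We call $T$, or its image in $M$, the \textbf{$\eta$-thin part}. By Lemma \ref{packing} the closed sets $T_A$ are at least $100$ apart. If $A$ is loxodromic and $T_A\neq\emptyset$, then $T_A$ contains the axis and the perpendicular from each of its points to the axis. If $A$ is parabolic, then $T_A$ contains the ray from each of its points to the fixed point. In both cases $T_A$ is $2$-quasiconvex.

\begin{lemma}\label{exit}
Let $y$ lie on a segment, with $d(y,T)\ge9$. Within distance $30$ of $y$, the segment has either a point at distance at least $10$ from $T$, or an endpoint outside $T$.
\end{lemma}

\begin{proof}
We may assume $d(y,T_A)<10$ for some $A$. If the segment met $N_4(T_A)$ on both sides of $y$, slimness would give $d(y,T_A)\le6$. So it avoids $N_4(T_A)$ on one side. If on that side it stayed in $N_{10}(T_A)$ for length $30$, slimness would put the midpoint of this stretch in $N_4(T_A)$. Hence it ends, or reaches distance $10$ from $T_A$, within length $30$.
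\end{proof}

\begin{lemma}\label{cusp}
Let $A$ be parabolic and let $c,r>0$. A segment with both ends in $N_c(T_A)$ meets $N_r(Go)$ only within a distance of its ends that is bounded in terms of $A,c,r$.
\end{lemma}

\begin{proof}
The segment lies in $N_{c+4}(T_A)$. This set meets $N_r(Go)$ in an $A$-cocompact set, because $T_A/A$ is a closed subset of $M$. If the lemma failed, a limit of translates would give a complete geodesic in $N_{c+4}(T_A)$. But $A$ acts freely and properly discontinuously on the complement of its fixed point in $X\cup\partial X$, so $T_A$ accumulates only at that point.
\end{proof}

\section{Sweep Geometry}\label{sec-sweep}

\subsection{Bounded Pants Decompositions}
Let $F$ be a compact connected orientable surface with $\chi(F)<0$. Let $\pi_1(F)$ act by isometries, not necessarily faithfully, on a complete CAT$(-1)$ space $Z$. A \textbf{move} replaces one curve of a pants decomposition by a curve crossing it minimally. Its \textbf{support} is the one-holed torus or four-holed sphere filled by the two curves. Fix once and for all a model pair of pants, a model for each of the two kinds of move, and finite generating sets for their fundamental groups. For the pair of pants use the three boundary loops.

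\begin{defn}
A pair of pants or a move is \textbf{$L$-bounded} if the corresponding generators move some point of $Z$ at most $L$. Such a point is a \textbf{site}. A decomposition is $L$-bounded if all its pants are.
\end{defn}

\begin{lemma}\label{connect}
Suppose that $\ell(\beta)\le L$ for each boundary curve $\beta$ of $F$. There is $L'\geq 1$, depending only on $L$ and $\chi(F)$, such that:
\begin{enumerate}
\item $F$ has an $L'$-bounded decomposition;
\item if $Z=X$, any two $L$-bounded decompositions are joined by $L'$-bounded moves through $L'$-bounded decompositions.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Triangulate $F$ with one vertex on each boundary component, or with a single vertex if $F$ is closed. Map the lifted vertices equivariantly to $Z$, so that boundary edges have length at most $L+1$. Give each triangle the possibly degenerate metric of its hyperbolic comparison triangle. By Reshetnyak's majorization theorem \cite{Re}, the vertex map extends to an equivariant $1$-Lipschitz map $f:\til F\to Z$.

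Add a small multiple of a fixed Riemannian metric, and attach a flat cylinder of height one to each boundary curve. Extend $f$ to be constant along the vertical lines of these cylinders. The area is bounded, and hence so is the energy of $f$. Let $m$ be the hyperbolic metric with geodesic boundary in the resulting conformal class. The cylinders bound its boundary lengths. By Bers' theorem, $F$ has a decomposition of bounded $m$-length. In each of its pants there is a point $x$, with injectivity radius bounded below, at which the generators have bounded $m$-length.

Any boundedly many loops of bounded $m$-length at such a point $x$ move some point of $Z$ a bounded amount. To see this, take a ball $B\subset\til F$ of bounded radius that contains $B(x,1)$ and its translates by these loops. It maps to $F$ with bounded multiplicity, so $\int_B|\nabla f|$ is bounded. By the Poincar\'e inequality the mean of $d(f(y),f(y'))$ over $B\times B$ is bounded. Hence so is the mean of $d(f(y),\gamma f(y))$ over $y\in B(x,1)$, for each of the loops $\gamma$. This proves (1).

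(2) Given an $L$-bounded decomposition, triangulate $F$ with one vertex on each curve and on each boundary component, so that these are edges. Map them to segments of length at most $L+1$, the other edges to geodesics, and the triangles to geodesic cones. Each cone has area at most $\pi$.

Two such maps are joined by a piecewise smooth homotopy through maps of bounded area and bounded boundary length. Indeed, the images of the vertices can be slid along geodesics, and triangulations with the same vertices are related by flips \cite{Ha}. A flip, or a change of cone point, replaces one disk spanning a geodesic polygon with at most four sides by another. Either disk can be deformed to the cone on that polygon from a corner. One contracts the disk along geodesics to the corner, which does not increase its area, and fills the gap with part of the cone.

Pull back the metric of $X$ along this homotopy and modify it as in (1). At each end of the family, also insert flat cylinders along the curves of the given decomposition, with height growing from $0$ to $1$. We obtain a continuous path of hyperbolic metrics, each carrying an equivariant map of bounded energy. The two given decompositions have bounded length at its ends.

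Cover the path by intervals on each of which a single decomposition has bounded length. Two decompositions of bounded length in one metric have bounded intersection number, so up to homeomorphism there are finitely many such pairs. They are therefore joined by moves whose curves are made of boundedly many arcs of the two, and so have bounded length. The two curves of a move form a spine of its support, and the injectivity radius is bounded below where they cross. The last paragraph of the proof of (1) now shows that all these moves and pants are bounded.
\end{proof}

Let $Z=X$, and let $P,P'$ be $L$-bounded decompositions of $F$. We define a \textbf{nested path} from $P$ to $P'$ by recursion on the number $\xi(F)$ of interior curves of a decomposition.
\begin{itemize}
\item If $\xi(F)\le1$, take the path given by Lemma \ref{connect} and erase its loops.
\item If $\xi(F)\ge2$, consecutive decompositions in that path share a curve. So there is a sequence of interior curves $\alpha_0\in P,\alpha_1,\dots,\alpha_p\in P'$, with $\ell(\alpha_i)\le L'$ and consecutive curves disjoint. Take a \emph{shortest} such sequence. By Lemma \ref{connect}(1), extend $\{\alpha_{i-1},\alpha_i\}$ to a bounded decomposition $P_i$, and put $P_0=P$, $P_{p+1}=P'$. Join $P_i$ to $P_{i+1}$ by nested paths in the components of $F\setminus\alpha_i$, taken one after the other. This part of the path is its $i$-th \textbf{block}.
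\end{itemize}
All pants and moves of a nested path are bounded in terms of $L$ and $\chi(F)$.

\subsection{Controlled Maps}
Realize a bounded decomposition by disjoint curves, and choose a $\theta$-shaped spine in each pair of pants. The curves and spines cut $F$ into annuli. Consider a lift of one annulus, with stabilizer $\langle\beta\rangle$, in a pair of pants with site $s$. A point $x\in Z$ is \textbf{$C$-controlled} for this annulus if $d_\beta(x)\le C$ and
\[
d_\beta(x)\le\eta\quad\text{or}\quad x\text{ lies within }C\text{ of the orbit of }s.
\]
An equivariant map $\til F\to Z$ is \textbf{controlled} if it sends each closed lifted annulus to controlled points. It is \textbf{standard} if:
\begin{itemize}
\item each lifted edge of a spine maps into a ball of bounded radius about a translate of the site;
\item each lift of a curve $\beta$ maps into $\{d_\beta\le\max(\eta,\ell(\beta))\}$;
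\item each annulus is mapped by a geodesic homotopy between its two sides.
\end{itemize}
In this subsection, constants depend only on $\eta$ and on the bounds in the hypotheses.

\begin{lemma}\label{join}
If both ends of a segment are $C$-controlled for an annulus, then all its points are $C'$-controlled for it. In particular, standard maps are controlled.
\end{lemma}

\begin{proof}
By convexity $d_\beta\le C$ on the segment. If $\ell(\beta)\ge\eta/2$, apply Lemma \ref{displ}(2). Otherwise let $C_0$ be the constant of Lemma \ref{displ}(1) for $C$ and $\eta/2$. Let $x$ be a point of the segment at distance more than $C+2C_0$ from the orbit of $s$. In each direction from $x$, either the segment ends within $2C_0$, or the point at distance $C_0$ from $x$ is at least $C_0$ from both ends. Either way we find a point with $d_\beta\le\eta$. By convexity $d_\beta(x)\le\eta$.
\end{proof}

\begin{lemma}\label{move}
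Let $P\to P'$ be a bounded move and $f$ a standard map for $P$. There are equivariant maps $f^*$ and $f'$, equal to $f$ off the interior of the support, such that:
\begin{enumerate}
\item on the support, $f^*$ is controlled for both $P$ and $P'$, using the site of the move;
\item $f'$ is standard for $P'$ and agrees with $f^*$ on the spines of $P'$.
\end{enumerate}
The constants for $f^*$ and $f'$ on the support depend only on $\eta$ and the bound of the move.
\end{lemma}

\begin{proof}
In the model of the move, fix spines for the old and new pants, and a boundary collar that misses these spines and the two curves. A $\theta$-shaped spine of a pair of pants is unique up to isotopy. So we can identify the model with the support in a way that matches the old curve and the old spines. Off the collar, choose $f^*$ to send a fixed fundamental domain into a ball of bounded radius about the site. On the collar, use a geodesic homotopy to the values of $f$ on the boundary. Then (1) follows from Lemma \ref{join}. To obtain $f'$, redefine $f^*$ on the new curve and on the annuli of $P'$ in the support.
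\end{proof}

\subsection{Constructing Sweeps}
Let $h\in G$ be loxodromic and let $s_i$ generate $G$. For large $k$ the elements $h$ and $h^ks_ih^k$ generate $G$, and they and their pairwise products are loxodromic. Let $\Delta_0$ be the union of the closed geodesics of all these elements. By Serre's lemma, if they are all elliptic on a tree, then $G$ fixes a point of the tree. So every compressing disk of $\Mb$ meets $\Delta_0$, and the exterior of $\Delta_0$ in $\Mb$ is irreducible with incompressible boundary. This has two consequences.

\begin{enumerate}
\item[(A)] There is $n_0$ such that each free homotopy class in $\Mb\setminus\Delta_0$ contains at most $n_0$ isotopy classes of essential simple closed curves on the non-toral components of $\partial\Mb$.
\item[(B)] Let $f:\partial\Mb\to M$ be homotopic to the inclusion in $\Mb\setminus\Delta_0$. Suppose that the lifted edges of some spine have images of diameter at most $L$, at a distance from $\Delta_0$ that is large in terms of $L$. Then the corresponding pair of pants has non-abelian image in $G$. In particular its boundary curves are non-trivial in $G$.
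\end{enumerate}
For (A), every essential annulus is homotopic into the characteristic submanifold \cite{JS,Jo}. Each $I$-bundle component gives a curve at most one partner, and the Seifert components meet the non-toral boundary in finitely many annuli. For (B), the commutator of the generators would otherwise bound a singular disk missing $\Delta_0$.

Let $f:\partial\Mb\to M$ be homotopic in $\Mb$ to the inclusion. For $x$ outside its image, let $w_f(x)\in\Z/2$ be the intersection number of $f$ with a proper ray from $x$. Under a homotopy of $f$, this changes by the local degree of the homotopy at $x$. A \textbf{track} of a homotopy is the path traced by one point.

\begin{prop}\label{sweep}
Let $\eta$ be so small that $T$ misses $N_1(\Delta_0)$. There are a constant $C$ and a function $C(t)$ with the following property. For every large $R$ there is a set $\NN\subset M$, the union of a standard core and the images of finitely many parabolic sets $T_A$, such that the following holds.

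For every finite union $\Delta$ of closed geodesics there are maps $f_0,\dots,f_m:\partial\Mb\to M$, homotopic to the inclusion and joined consecutively by geodesic homotopies. Each homotopy comes with at most $C$ points of $M$, called its \textbf{stations}, and:
\begin{enumerate}
\item $f_0$ misses $\Delta$, and $w_{f_0}=1$ on $\Delta$;
\item $f_m$ has image in $\NN$, and $w_{f_m}=0$ outside $\NN$;
\item the image of each $f_j$ lies in the union of $T$ and $C$ balls of radius $C$;
\item each non-constant track of each homotopy lies in $T\cup B(s,C)$ for one of its stations $s$;
\item each station has $\mu(s)\le C$ and $d(s,o)\ge R-C$;
\item each ball of radius $t$ contains at most $C(t)$ stations, counted with multiplicity.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Delta_0\subset\Delta_1\subset\cdots$ be finite unions that exhaust the closed geodesics. It is enough to treat $\Delta_k$ for infinitely many $k$, so we pass to subsequences freely. In this proof, ``bounded'' means bounded independently of $k$ and $R$.

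\smallskip
\noindent\textbf{Step 1: The outer surface.}
Let $Z_k$ be the metric completion of the universal cover of $M\setminus\Delta_k$. Since $\Delta_k$ is an embedded totally geodesic submanifold of codimension two, $Z_k$ is CAT$(-1)$ and $M\setminus\Delta_k$ is aspherical. This is Gromov's theorem on branched covers; see \cite{Al}. There is an equivariant $1$-Lipschitz map $Z_k\to X$.

Let $S$ be a non-toral component of $\partial\Mb$. By Lemma \ref{connect}(1), $S$ has a bounded decomposition for the action of $\pi_1(S)$ on $Z_k$. Take a standard map $\til S\to Z_k$, with $\eta/2$ in place of $\eta$. Each singular point of $Z_k$ has arbitrarily small neighborhoods whose regular part is contractible. So an arbitrarily small equivariant perturbation moves our map off the singular set. It then descends to a map $f_0:S\to M\setminus\Delta_k$, which is controlled for the action on $X$. By asphericity, $f_0$ is homotopic to the inclusion in $\Mb\setminus\Delta_k$.

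A curve $\beta$ of the decomposition may be trivial in $G$. It is nevertheless essential in $M\setminus\Delta_0$, so points of $Z_k$ with $d_\beta\le\eta/2$ project to within $\eta$ of $\Delta_0$. Thus the annuli of such a curve stay within bounded distance of the sites or of $\Delta_0$.

On a toral component, define $f_0$ by pushing a torus towards its parabolic fixed point, as in Lemma \ref{model}. Stop once it lies in the collar beyond $\Delta_k$ and lifts into $\{d_\beta\le\eta\}$, for a fixed non-trivial $\beta$ in its group. Now (1) holds, and so does (3) for $f_0$.

\smallskip
\noindent\textbf{Step 2: Near and far pants.}
Pass to a subsequence so that the site of each pair of pants either stays in a compact subset of $M$ or leaves every compact subset. Call the pants \emph{near} or \emph{far} accordingly. Far pants are non-abelian by (B). A curve $\beta$ between a near and a far pair of pants is controlled from both sides, so for large $k$ it lifts into $\{d_\beta\le\eta\}$. Keeping these curves and all spines fixed, make the map standard on the far pants by one geodesic homotopy. Take the far sites as its stations. Lemma \ref{join} gives (4), and in particular the homotopy misses $\Delta_0$.

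\smallskip
\noindent\textbf{Step 3: Moving inwards.}
Let $F_k\subset\partial\Mb$ be a component of the union of the far pants. For a boundary curve $\beta$ of $F_k$, the function $d_\beta$ is bounded along a segment joining a far site to a near one. Slide the geodesic loop of $\beta$ along this segment, starting from the far end. Stop when it reaches the near site or comes to distance $1$ from $\Delta_0$. The result is a loop of bounded length in a fixed compact subset of $M\setminus\Delta_0$. By (A) there are finitely many possibilities for $\beta$. So we may assume that $F_k=F$ is independent of $k$.

Fix a bounded decomposition $P^*$ of $F$, by Lemma \ref{connect}(1), and take a nested path from the current decomposition of $F$ to $P^*$. Perform its moves for as long as all pants of $F$ have sites at distance more than $R$ from $o$ in $M$. Each move is performed by the two geodesic homotopies from $f$ to $f^*$ to $f'$ of Lemma \ref{move}, with the site of the move as station.

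We check inductively that these homotopies miss $\Delta_0$. The old pants are non-abelian, so by Lemma \ref{displ}(3) their sites are within bounded distance of the site of the move. This gives (5). By Lemma \ref{join} the first homotopy satisfies (4), so it misses $\Delta_0$ when $R$ is large. By (B) the new pants are non-abelian. Hence the second homotopy also satisfies (4) and misses $\Delta_0$. Property (3) persists because the maps are controlled.

When we stop, some pair of pants of $F$ either has its site within $R$ of $o$ or belongs to $P^*$. In both cases the site lies in a compact set independent of $k$. Pass to a subsequence, divide the pants into near and far again, and repeat this step. The number of near pants increases in each round, so after boundedly many rounds all pants are near. The bounds in each round depend only on those of the previous round. Let $f_m$ be the final map.

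\smallskip
\noindent\textbf{Step 4: Counting stations.}
By Lemmas \ref{packing} and \ref{displ}(3), the stations in a ball of radius $t$ fall into sets of bounded diameter, whose number is bounded in terms of $t$. So for (6) it suffices to count, in one round, the moves whose sites lie within a fixed bounded distance of a given station $z$. Call these moves \emph{local}.

Let $\CC$ be the set of boundary curves of the pants that occur in this round with site within $C_1$ of $z$, where $C_1$ is a large constant. Each of them is homotopic in $\Mb\setminus\Delta_0$ to a geodesic loop of bounded length at $z$. By Lemma \ref{packing} and (A), $\#\CC$ is bounded.

Consider a stage of the recursion, with surface $F'$ and sequence $(\alpha_i)$, and suppose that the $i$-th block contains a local move. In the decomposition at that moment, walk from a pair of pants of the move to $\alpha_i$ through distinct adjacent pants of $F'$. By Lemma \ref{displ}(2), crossing a curve with $\ell>1$ changes the site by a bounded amount. For suitable $C_1$ it follows that either $\alpha_i\in\CC$, or $\alpha_i$ is disjoint from an interior curve $\beta\in\CC$ of $F'$ with $\ell(\beta)\le1$. Since the sequence $(\alpha_i)$ is shortest, each such $\beta$ accounts for at most three indices. Thus at most $4\#\CC$ blocks contain local moves.

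When $\xi(F')=1$ no curve is repeated, so there are at most $\#\CC$ local moves. By induction there are at most $(8\#\CC)^{\xi(F)}$ in all. This proves (6).

\smallskip
\noindent\textbf{Step 5: The inner surface.}
All sites of $f_m$ lie in a compact set independent of $k$, so its curves represent finitely many conjugacy classes of $G$. If a curve is trivial or loxodromic, its annuli lie in a fixed compact set. Hence there is a compact $Q\subset M$, independent of $k$, outside which $f_m$ consists of pieces of annuli and tori that lift into sets $D=\{d_\beta\le\eta\}$. Here $\beta$ runs over a finite list of parabolics.

Let $A$ be the maximal abelian subgroup containing $\beta$. It acts freely on the convex set $D\subset T_A$ and has a compact classifying space. So there is a continuous $A$-equivariant map $\pi:D\to D$ whose image lies in an $A$-cocompact set. Move each point $x$ of the lifted piece along $[x,\pi(x)]$, by a fraction that grows from $0$ over $Q$ to $1$ outside $N_1(Q)$. This moves $f_m$ into a standard core containing $Q$ and independent of $k$, and the non-constant tracks stay in the images of the sets $T_A$. Let $\NN$ be the union of that core and these images. Then (2) holds.
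\end{proof}

\section{Existence of Cannon-Thurston Maps}\label{sec-ct}

Let $H<G$ be the image of the fundamental group of a component of $\partial\Mb$. It is the fundamental group of a compression body \cite{Bon}, hence a free product of closed surface groups and infinite cyclic groups. Each factor of genus at least two contains an element that is loxodromic on $X$. Otherwise the factor would be parabolic, and its generators would move some point arbitrarily little, contrary to Lemma \ref{packing}. Choose one loxodromic in each such factor.

Fix $r_1$ as in Lemma \ref{crit}. We then choose, in order:
\begin{itemize}
\item $r_0>r_1+c_0$ such that the axes of the chosen loxodromics lie in $N_{r_0-5}(Go)$;
\item a standard core $W$ whose preimage $\til W$ contains $N_{r_0}(Go)$;
\item $r$ such that $\til W\subset N_{r-20}(Go)$;
\item $\eta$ as in Proposition \ref{sweep}, so small that $T$ misses $N_{r+10}(Go)$.
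\end{itemize}

\subsection{Polynomial Growth}
Apply Proposition \ref{sweep} with any large $R$. By (1) and (2), a point of a closed geodesic lies in $\NN$ or on a non-constant track. By (4) and (5), there is therefore $L_*$ such that
\begin{equation}\label{fill}
\mu(x)\le L_*\quad\text{for every }x\notin T\text{ on a closed geodesic.}
\end{equation}
Let $D$ exceed the constant of Lemma \ref{displ}(3) for $L_*$. Let $V$ be a maximal $D$-separated set of points of $M$ that lie on closed geodesics and have $\mu\le L_*$. Make $V$ a graph by joining two points, along a shortest geodesic, whenever their distance is at most $2D+50$.

Each lifted vertex is moved at most $L_*$ by a non-commuting pair, and distinct vertices require distinct pairs. By Lemma \ref{packing}, the number of vertices in a ball of $M$ is bounded in terms of its radius. In particular the degree of $V$ is bounded, say by $d$.

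\begin{prop}\label{growth}
There is $n_1$ such that every ball of radius $t$ in the graph $V$ has at most $((d+1)(t+1))^{n_1+1}$ vertices.
\end{prop}

\begin{proof}
The function $\mu$ is bounded on the edges of $V$. So we can choose $\eta'\le\eta$ such that the $\eta'$-thin part misses the graph. Apply Proposition \ref{sweep} with $\eta'$ and a fixed large $R$.

Suppose that $V$ contains a subdivision of the complete rooted binary tree with $2^n$ leaves. Take $\Delta$ to contain its vertices, and let $U_j$ be the set of those at which $w_{f_j}$ is defined and equal to $1$. By (1)--(4) there is $q$, independent of the tree, such that:
\begin{itemize}
\item $U_0$ contains every vertex, and $\#U_m\le q$;
\item $U_j$ and $U_{j+1}$ differ in at most $q$ vertices;
\item at most $q$ edges of the tree join $U_j$ to its complement.
\end{itemize}
The number of leaves below any edge is a power of two. So the number of leaves in $U_j$ is a sum of at most $q+1$ terms $\pm2^i$ with $0\le i\le n$, and it takes at most $(2n+3)^{q+1}$ values. On the other hand it passes from $2^n$ to at most $q$ in steps of size at most $q$. Thus $2^n\le q(2n+3)^{q+1}$, which gives a bound $n\le n_1$.

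Now take a breadth-first spanning tree of a ball of radius $t$. The \emph{order} of a vertex is the largest $n$ for which a subdivided complete binary tree with $2^n$ leaves lies at or below it. The vertices of maximal order form a path from the root, since two children of the same order give their parent a larger order. Removing this path leaves at most $d(t+1)$ trees of smaller order. The estimate follows by induction on the order.
\end{proof}

\subsection{Straightening Tracks}
We concatenate the homotopies of Proposition \ref{sweep} and call the result the \textbf{sweep}. Its tracks are broken geodesics. The next proof combines the bisection argument from Frink's metrization lemma with a slim triangle property for thick points, of the kind used in \cite{Si}.

\begin{lemma}\label{tracks}
If $R$ is large enough, the geodesic joining the ends of any non-constant subpath of a lifted track of the sweep misses $N_r(Go)$.
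\end{lemma}

\begin{proof}
All constants in this proof are independent of $R$. Write the subpath as a broken geodesic $x_0,\dots,x_n$ with non-constant sides. The $i$-th side lies over $T\cup B(s_i,C)$, where $s_i$ is a station, and different sides come from different homotopies.

Each $x_i$ is joined to $\HH\cup\Lambda_G$ by a geodesic that either lies in $T$ or has bounded length and starts near a station. In the second case we use Lemma \ref{displ}(3). Let $y\in[x_i,x_j]$ have $d(y,T)\ge10$. By slimness, one of two things happens. Either $y$ is within bounded distance of $s_{i+1}$ or $s_j$ in $M$, or $y$ is within $5$ of an axis. In the latter case \eqref{fill} puts $y$ within $D+5$ of a vertex of $V$, and we call $y$ \emph{good}.

Define the \emph{height} of a vertex to be its graph distance from the finite set of vertices within $r+D+5$ of $o$. For a station $s$, let $h(s)\le\infty$ be the least height of a vertex within $C_2$ of $s$, where $C_2$ is a large constant. Give the $i$-th side the weight $2^{-h(s_i)/2}$. By Proposition \ref{growth} and (6), the number of stations with $h\le t$ is at most a fixed polynomial in $t$. By (5), the least value of $h$ tends to infinity with $R$. So for large $R$ the total weight $\omega$ of the sides is less than $1/2$.

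Suppose that $[x_0,x_n]$ contains a point of $N_r(Go)$. This point is far from all stations and at least $10$ from $T$. So it is good, and its vertex has height $0$.

We now shrink the range of indices in rounds. In each round, split the current range into a single side and at most two ranges, each carrying at most half its weight. At most two slim triangles lead from the geodesic spanning the current range to a geodesic spanning one of these parts. At each triangle, move the current good point by at most $1$ to another side, and then apply Lemma \ref{exit}. If the result is good, it is within $31$ of the previous point, so the height has increased by at most one. Otherwise it is within bounded distance of a station of the current range, and we stop. We also stop on reaching a single side, since its points outside $T$ are within $C$ of its station.

Suppose that we stop in round $k$, near the station $s$. For suitable $C_2$ we have $h(s)\le2k$. The range at the start of this round has weight at most $2^{1-k}\omega$. Hence $2^{-k}\le2^{-h(s)/2}\le2^{1-k}\omega$, contradicting $\omega<1/2$.
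\end{proof}

Fix such an $R$ and the corresponding set $\NN$, with standard core $W'$. From now on ``bounded'' means bounded in terms of the data fixed so far.

\subsection{Shadows of Excursions}
An \textbf{excursion} is a segment of an axis with ends on $\partial\til W$ and interior in a component $E$ of $X\setminus\til W$. After translating, we may assume that $E$ is one of finitely many components, and that its stabilizer is one of the groups $H$ above.

Say that $w\in G$ is \textbf{$t$-attached} to $z\in X$ if $[wo,z]$ meets $N_t(Go)$ only within bounded distance of $wo$. By slimness, any element at bounded distance from $w$ is then $(t-1)$-attached to $z$.

\begin{lemma}\label{shadow}
For each excursion $\tau$ there is a path in the Cayley graph of $H$ whose ends are within bounded distance of the ends of $\tau$, and each of whose vertices is $(r-3)$-attached to a point of $\tau$.
\end{lemma}

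\begin{proof}
Take a sweep for which $\Delta$ contains the image of $\tau$. Lift it to a proper map $\Phi:\widehat S\times[0,m]\to X$, where $\widehat S$ is the induced cover of $\partial\Mb$. At time $0$ it misses $\tau$. It misses the ends of $\tau$ at all times, because non-constant tracks miss $N_r(Go)$. After an arbitrarily small perturbation, $\Phi$ is transverse to $\tau$. Then $J=\Phi^{-1}(\tau)$ is a compact $1$-manifold with boundary in $\widehat S\times\{m\}$.

Put $\Psi(x,t)=\Phi(x,m)$. The mod $2$ chains $\Phi_*J$ and $\Psi_*J$ have the same boundary, so
\[
(\tau+\Phi_*J)+\Psi_*J
\]
has the same boundary as $\tau$. The chain in brackets lies on $\tau$, with multiplicity $w_{f_m}$ at a generic point. By Proposition \ref{sweep}(2), both it and $\Psi_*J$ lie over $N_1(\NN)$. So the ends of $\tau$ are joined by a path $\gamma$ lying over $N_1(\NN)$. By Lemma \ref{tracks}, each point of $\gamma$ either lies on $\tau$ or is joined to $\tau$ by a segment missing $N_{r-1}(Go)$. In particular $\gamma$ lies in the closure of $E$.

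A point of $\gamma$ at bounded distance from $Go$ is at bounded distance from some $wo$ with $w\in H$. This $w$ is $(r-2)$-attached to a point of $\tau$.

Now consider a maximal stretch of $\gamma$ lying outside the preimage of $N_1(W')$. It lies in $N_1(T_A)$ for a single parabolic $A$, and up to translation only finitely many pairs $(E,A)$ occur. The ends of the stretch lie in a subset of $N_1(T_A)$ on which the finitely generated group $H\cap A$ acts cocompactly. So they are joined by a chain of points $wo$, with $w\in H$, that has bounded steps and stays within bounded distance of $T_A$.

If the stretch stays within a suitable bounded distance of $Go$, we treat its points as before. Otherwise it contains a point $x$ so far from $Go$ that, by Lemma \ref{cusp}, each $w$ in the chain is $r$-attached to $x$. Then each such $w$ is $(r-2)$-attached to a point of $\tau$, and we replace the stretch by the chain. Finally, fill in the bounded steps by edges of the Cayley graph.
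\end{proof}

\begin{lemma}\label{excursion}
Let $vo$ and $v'o$ be within bounded distance of the ends of an excursion $\tau$. If $uy_0$ is within bounded distance of $[vy_0,v'y_0]$, then $u$ is $(r-4)$-attached to a point of $\tau$.
\end{lemma}

\begin{proof}
Generate $H$ by generators of its free factors, and let $\gamma$ be the path of Lemma \ref{shadow}. We may assume that it runs from $v$ to $v'$. It suffices to show that $u$ is within bounded distance of $\gamma$. Since $\tau$ stays at least $r_0$ from $Go$, slim quadrilaterals give:
\begin{itemize}
\item[$(*)$] For vertices $w,w'$ of $\gamma$, the segment $[wo,w'o]$ meets $N_{r_0-3}(Go)$ only within bounded distance of its ends.
\end{itemize}
Write $v^{-1}v'$ in free product normal form. The path $\gamma$ passes through the ends of every syllable, and it contains a path joining them inside the corresponding coset.

We claim that, in a coset of a factor $\Sigma$ of genus at least two, the word geodesic of the syllable lies within bounded distance of that path. Suppose not. After translation we get paths in $\Sigma$ that satisfy $(*)$ uniformly and leave every finite set, and whose ends converge to distinct points of the circle $\partial\Sigma$. Pass to a subsequence. By planarity there is an open arc of $\partial\Sigma$ such that each ray from the base point to this arc is crossed by all but finitely many of the paths.

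Choose non-commuting conjugates $g,g'\in\Sigma$ of the loxodromic chosen for $\Sigma$, with attracting points in this arc. The paths then contain vertices $w_n,w_n'$ within a fixed distance of higher and higher powers of $g$ and $g'$. So $[w_no,w_n'o]$ converges to the geodesic of $X$ joining the attracting points of $g$ and $g'$. This geodesic is asymptotic to the axis of $g$, and therefore meets $N_{r_0-4}(Go)$. This contradicts $(*)$ and proves the claim.

The group $H$ is geometrically finite on $Y$. Indeed it is either abelian or a finitely generated subgroup of a geometrically finite group of infinite covolume. So we may assume $u\in H$. Quasigeodesics far from the base point have small Floyd length. Hence, by Floyd's theorem, every uniform quasigeodesic of $H$ from $v$ to $v'$ passes within bounded distance of $u$.

Apply this to a quasigeodesic that follows the normal form. In the cyclic factors and those of genus at least two, use word geodesics, which lie near $\gamma$. In a $\Z^2$ factor we can detour around $u$, unless $u$ is near an end of the syllable, and those ends lie on $\gamma$. So $u$ is within bounded distance of $\gamma$.
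\end{proof}

\subsection{Proof of Theorem \ref{main}}
We verify the criterion of Lemma \ref{crit}. Suppose that $[ao,bo]$ meets $B(o,r_1)$. Let $\tau$ be a segment of an axis with ends within $c_0$ of $ao$ and $bo$. Its ends lie in $\til W$, and it meets $B(o,r_0)$.

Subdivide $\tau$ at points $z_0,\dots,z_p$. Here $z_0$ is its initial point, and $z_{i+1}$ is the first point of $\tau\cap\til W$ at distance at least $1$ beyond $z_i$, or the terminal point if there is none. Each piece $[z_i,z_{i+1}]$ is a segment of length at most $1$, possibly followed by an excursion. Some $z_l$ lies within $r_0+1$ of $o$. If $l=0$ or $l=p$ we are done, so assume $0<l<p$.

Choose $v_i\in G$ with $d(v_io,z_i)\le r$, taking $v_0=a$ and $v_p=b$. Put $\sigma_i=[v_iy_0,v_{i+1}y_0]$ and $\sigma=[ay_0,by_0]$. Fix an invariant family of disjoint horoballs at the cusps of $Y$, missing $Gy_0$. Call the points of $Y$ outside them \emph{thick}. Thick points lie within some distance $c_1$ of $Gy_0$.

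Say that $w\in G$ is \emph{marked by $i$} if $wy_0\in N_{c_1}(\sigma_i)$. By Lemma \ref{excursion}, such a $w$ is $(r-4)$-attached to a point of $[z_i,z_{i+1}]$. Call two elements of $G$ \emph{neighbors} if their orbit points in $Y$ are within bounded distance of each other, or of the boundary of the same horoball. By Lemma \ref{cusp}, if $w,w'$ are neighbors then $[wo,w'o]$ meets $N_r(Go)$ only within bounded distance of its ends.

\smallskip
\noindent\textbf{Step 1.} \emph{Let $w_0,\dots,w_t$ be a chain of neighbors, with $w_0$ marked by $i$ and $w_t$ marked by $j$. Then $|i-j|\le C_3(t+1)$ for a constant $C_3$.}

Let $w_0$ and $w_t$ be attached to $z$ and $z'$, and project the broken geodesic $z,w_0o,\dots,w_to,z'$ to $\tau$. Each subdivision point between $z$ and $z'$ lies between the projections of the ends of some side. By slimness it is within $2$ of one of these projections or of that side. In the second case, since it lies in $N_{r-20}(Go)$, it is within bounded distance of some $w_ko$. So all these subdivision points lie in $t+3$ balls of bounded radius. They are $1$-separated along $\tau$, and the assertion follows.

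\smallskip
\noindent\textbf{Step 2.} \emph{The geodesic $\sigma$ lies within bounded distance of $\bigcup\sigma_i$.}

Let $x\in\sigma$ be farthest from $\bigcup\sigma_i$, at distance $\rho$. Let $x^\pm\in\sigma$ be at distance $2\rho$ from $x$ on either side, or be the ends of $\sigma$ if those come first. Let $y^-\in\sigma_i$ and $y^+\in\sigma_j$ be nearest points of the union to $x^-$ and $x^+$. Then $d(y^-,y^+)\le6\rho$.

If $y^-$ lies in a horoball, then $\sigma_i$ meets the boundary of that horoball, and similarly for $y^+$. So an element marked by $i$ is joined to one marked by $j$ by a chain of $O(\rho+1)$ neighbors. By Step 1, $|i-j|=O(\rho+1)$. Thus $[x^-,x^+]$ is one side of a geodesic polygon with $O(\rho+1)$ sides, and all the other sides stay at least $\rho$ from $x$. Slimness gives $\rho\le\log_2(\rho+1)+O(1)$, so $\rho$ is bounded.

\smallskip
\noindent\textbf{Step 3.}
The thick points of $\sigma$, taken in order, give a chain of neighbors from $a$ to $b$. A geodesic that is at bounded depth in a horoball leaves it within bounded distance in one direction. So by Step 2 each member of the chain is within bounded distance of a marked element.

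Since $a$ is marked by $0$ and $b$ by $p-1$, we find neighbors $w,w'$, marked by $i<l$ and $j\ge l$ respectively, with $wy_0$ and $w'y_0$ within bounded distance of $\sigma$. Let them be attached to $z\in[z_i,z_{i+1}]$ and $z'\in[z_j,z_{j+1}]$. Then $z_l\in[z,z']$ lies within $2$ of
\[
[z,wo]\cup[wo,w'o]\cup[w'o,z'].
\]
It is therefore within bounded distance of $wo$ or $w'o$. Since $d(z_l,o)\le r_0+1$, one of $w,w'$ belongs to a finite set independent of $a$ and $b$. Hence $\sigma$ passes within bounded distance of $y_0$, as required. \qed

\section{Applications}\label{sec-app}

\subsection{Kleinian Groups and Pinched Curvature}

\begin{cor}
Suppose that the curvature of $X$ lies in $[-b^2,-1]$ for some $b$. Then the conclusions of Theorem \ref{main} hold for every finitely generated $G$ as in the Introduction. In particular, the orbit map of every finitely generated non-elementary Kleinian group extends continuously to its Floyd compactification.
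\end{cor}

\begin{proof}
The manifold $M$ is tame by \cite{Ag,CG}, and by \cite{Bo1} in variable curvature. Volume comparison gives $\delta(G)\le2b$. A finitely generated Kleinian group has a torsion-free subgroup of finite index, and the two groups have the same Floyd boundary.
\end{proof}

The last assertion is McMullen's conjecture \cite{Mc}, which is deduced in \cite{Mj2} from the existence of Minsky models.

\subsection{Local Connectivity}

\begin{cor}
Under the hypotheses of Theorem \ref{main}, suppose that $G$ is not a non-trivial free product. Then $\Lambda_G$ is connected and locally connected. If $G$ is a closed surface group and $\Lambda_G=\partial X$, there is a $G$-equivariant sphere-filling curve $S^1\to\partial X$.
\end{cor}

\begin{proof}
We may assume that $M$ is not closed. Since $\partial\Mb$ is incompressible, $\partial Y$ is connected, and it is then locally connected by \cite{AM}. The Cannon-Thurston map sends $\partial Y$ onto $\Lambda_G$, and a Hausdorff continuous image of a Peano continuum is a Peano continuum. For a closed surface group, $\partial Y$ is a circle.
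\end{proof}

\end{document}
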